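\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}{\it Example}[section]
\newtheorem{crl}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\RR}{\mathbb{R}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\chH}{\hat{\mathcal H}}\newcommand{\Tr}{{\rm Tr}}\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\begin{center}
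{\Large\bf On functional relations and the conformal spectrum\\ of unitary affine Hecke chains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the low-lying spectrum of the Hecke chain in the unitary path representations of the affine Hecke algebra at $q=e^{i\pi/(N+k)}$, for all $N,k\ge2$. We prove that the rescaled spectrum converges, with multiplicities, to that of the unitary minimal model of the $W_N$ algebra. The case $N=2$ gives the whole unitary Virasoro series. The proof uses functional relations for fused transfer matrices and makes no assumption about their zeros.
\end{abstract}

\section{Introduction}

The unitary representations of the Hecke algebra at roots of unity are the state spaces of the critical restricted solid-on-solid (RSOS) models \cite{ABF,JMO} and of anyonic chains such as the golden chain \cite{Fe}. It has been expected since the 1980s that these models are lattice realizations of the unitary minimal models of the Virasoro and $W_N$ algebras \cite{Hu,JMO,PS,BaRe}. The most concrete form of this expectation concerns the Hamiltonian. On a long chain its low-lying eigenvalues should reproduce the central charge, the conformal weights and the characters of the field theory.

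The standard way to extract these data is to solve functional relations for fused transfer matrices \cite{KP,ZP,KNS}. Isaev \cite{Is} and Babichenko and Regelskis \cite{BR} developed fusion inside the affine Hecke algebra, with the aim of using such relations to find the spectra of Hecke chains. The relations do not suffice on their own. One also has to know where the eigenvalues vanish, and this is usually inferred from numerics or from the string hypothesis. One has to know, moreover, that no low-lying state has been missed. There are rigorous treatments of the Ising chain, which is a free fermion system (see e.g.\ \cite{ZW}), and of particular families of Bethe states of the six-vertex model \cite{Ko,DK}. We know of no published proof of the conformal spectrum for an interacting RSOS chain.

The objective of this paper is to give such a proof, for every rank and level. We consider the chain of length $L$ closed by the affine generator of the Hecke algebra, and show that its $i$-th eigenvalue is
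\[
E_i=L\,e_\infty+\frac{2\pi v}{L}\Big(x_i-\frac{c}{12}\Big)+o(L^{-1}).
\]
Here $e_\infty$ and $v$ are explicit, while $c$ and $x_0\le x_1\le\ldots$ are the central charge and the complete list of scaling dimensions in the corresponding sector of the coset theory $\widehat{sl}(N)_{k-1}\oplus\widehat{sl}(N)_1/\widehat{sl}(N)_k$.

The main idea is to remove the sites of the chain one at a time, by sending their inhomogeneities to infinity. Unitarity and the Hirota relation show that a site leaving at one end does not disturb the excitations at the other end. Conservation of momentum then gives the change in energy. The resulting recursion is that of the one-dimensional configuration sums, which are known to be the coset characters. Bethe roots are needed for only one state for each weight of level $k-1$.

The paper is organized as follows. Section 2 introduces the representations and recalls the path formula for the characters. In Section 3 we define the fused transfer matrices and bound them uniformly in $L$. In Section 4 we show that their spectrum is simple and label it by paths. In Section 5 we compute the energies of the ground paths. The main theorem is stated and proved in Section 6, which ends with some low-rank cases. The notation is collected in Appendix A.

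\section{Preliminaries}

In this section we fix the notation and recall the facts we need about representations and characters. Throughout, $N,k\ge2$ are fixed and
\[
n=N+k,\qquad q=e^{i\pi/n},\qquad \gamma=N/n,\qquad [m]=\frac{q^m-q^{-m}}{q-q^{-1}} .
\]
Constants $C,c_0,c_1,\ldots$ depend only on $N$ and $k$.

\subsection{Affine Hecke algebra and its unitary representations}

The affine Hecke algebra $\chH_L$ has generators $\sigma_1,\ldots,\sigma_{L-1}$ and $\tau_1^{\pm1}$. The $\sigma_i$ obey the braid relations and $(\sigma_i-q)(\sigma_i+q^{-1})=0$. The element $\tau_1$ commutes with $\sigma_1\tau_1\sigma_1$ and with $\sigma_i$ for $i>1$. We put $\tau_{j+1}=\sigma_j\tau_j\sigma_j$. The translation $U=\tau_1\sigma_1\cdots\sigma_{L-1}$ satisfies $U\sigma_i=\sigma_{i+1}U$ for $i<L-1$. The Hamiltonian is
\begin{equation}\label{H}
H=\sum_{i=0}^{L-1}(\sigma_i-q),\qquad \sigma_0=U\sigma_{L-1}U^{-1}.
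\end{equation}

Let $\cC$ be the semisimple quotient of the category of tilting modules of $U_q(gl_N)$, and let $V$ be the vector representation. The simple objects of $\cC$ are the dominant weights $\nu\in\ZZ^N$ with $\nu_1-\nu_N\le k$. We write $|\nu|=\sum\nu_i$ and $\ell_i(\nu)=\nu_i+\rho_i$, where $\rho_i=\frac{N+1}2-i$. The numbers $\ell_i(\nu)$ are distinct modulo $n$.

The category $\cC$ is a unitary ribbon category \cite{We}. Thus its braidings are unitary, and the partial quantum trace $\Tr_W$ increases norms by a factor of at most $\dim_qW$. The double braiding on $\nu\otimes V$ equals $q^{2m}$ on the summand obtained by adding a box of content $m$. A loop of colour $W$ around $\nu$ equals the character $\chi_W(q^{2\ell(\nu)})$.

The algebra $\chH_L$ acts on
\[
\cV^L_{\mu\lambda}={\rm Hom}_\cC(\lambda,\mu\otimes V^{\otimes L}),
\]
with $\sigma_i$ the braiding and $\tau_1$ the double braiding with $\mu$. These operators are unitary, and $H$ is Hermitian. An orthonormal basis is given by the {\it paths} $p=(\mu=\mu^0,\mu^1,\ldots,\mu^L=\lambda)$ of simple objects, in which $\mu^j$ is obtained from $\mu^{j-1}$ by adding one box. Let $i_j$ be the row and $b_j$ the content of this box. Then
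\begin{equation}\label{rep}
\tau_j\,p=q^{2b_j}p,\qquad (q-\sigma_j)\,p=\frac{[d-1]}{[d]}\,p+\frac{\sqrt{[d-1][d+1]}}{|[d]|}\,p',
\end{equation}
where $d=b_{j+1}-b_j$ and $p'$ has steps $j$ and $j+1$ interchanged. The $\tau_j$ separate the paths.

Adding $(1,\ldots,1)$ to both $\mu$ and $\lambda$ does not change $H$. We may therefore regard $\mu$ and $\lambda$ as elements of the finite set $P_k$ of dominant $sl_N$ weights of level at most $k$, with $L\equiv|\lambda|-|\mu|$ modulo $N$.

\subsection{Paths and coset characters}

For $r\in P_{k-1}$ and $\lambda\in P_k$, let $\Lambda$ be the level one weight congruent to $\lambda-r$ modulo the root lattice. Let $\cM_{r,\lambda}$ be the multiplicity space of the level $k$ module $\lambda$ of $\widehat{sl}_N$ in the tensor product of the level $k-1$ module $r$ and the level one module $\Lambda$. It carries the coset Virasoro operator $L_0$ \cite{GKO}, with central charge
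\[
c=(N-1)\Big(1-\frac{N(N+1)}{n(n-1)}\Big).
\]
Using the $sl_N$ scalar product in which roots have square $2$, we put
\begin{equation}\label{g}
h_r=\frac{\|r+\rho\|^2}{2n(n-1)}-\frac{N-1}{24},\qquad g(\nu)=\frac{(\nu,\rho)}N-\frac{\|\nu+\rho\|^2}{2n}.
\end{equation}

A {\it height sequence} of a path is a sequence of integers $D_j$ such that
\begin{equation}\label{D}
0\le D_{j+1}-D_j<N,\qquad D_{j+1}-D_j\equiv i_{j+1}-i_j-1\pmod N .
\end{equation}
It is unique up to an additive constant. A {\it ground path} is a path of constant height. Its rows run cyclically through $1,\ldots,N$. After each step in row $N$ it returns to the same weight $r\in P_{k-1}$, which we call its {\it type}.

\begin{prop}[\cite{JMO,JMMO}]\label{paths}
Consider the paths, infinite to the left, which end at $\lambda$ and agree far to the left with a ground path of type $r$. Normalize their heights to vanish far to the left. Then the eigenvalues of $L_0-c/24$ on $\cM_{r,\lambda}$, with multiplicities, are the numbers
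\begin{equation}\label{L0}
h_r-g(r)+g(\lambda)+\frac1N\sum_jD_j .
\end{equation}
\end{prop}

To compare with the usual statement, recall that these paths are the highest weight elements of weight $\lambda$ in the crystal $B(r)\otimes B(\Lambda)$. The sum $\sum D_j$ is the principal degree in $B(\Lambda)$. Hence the level one Sugawara energy is $(\sum D_j+(\lambda-r,\rho))/N$. Adding the Sugawara weight of $r$ and subtracting that of $\lambda$ gives \eqref{L0}.

By reversing the path and dualizing its weights, we obtain the same statement for paths which start at $\mu$ and are infinite to the right. In that case the space is $\cM_{r,\mu}$, and \eqref{L0} contains $g(\mu)$ and $-D_j$ in place of $g(\lambda)$ and $D_j$.

\section{Fused transfer matrices and their functional relations}

In this section we introduce the transfer matrices and normalize them so that they are bounded in a strip, uniformly in $L$.

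Choose inhomogeneities $z_j=e^{\gamma\theta_j}$, with $\theta_j$ real unless stated otherwise, and put $\phi(u)=\prod_j(1-u/z_j)$. For $J\subset\{1,\ldots,L\}$, let $O_J(W)$ be the horizontal loop of colour $W$ which encloses $\mu$ and the strands in $J$, and passes behind the other strands. Define
\begin{equation}\label{T}
T_W(u)=\sum_J O_J(W)\prod_{j\in J}(-u/z_j).
\end{equation}
Equivalently, $T_W(u)$ is the trace $\Tr_W$ of a product of braidings and of one factor $1-uM/z_j$ for each site, where $M$ is the double braiding of $W$ and $V$. In particular,
\begin{equation}\label{TV}
T_V(u)=\Tr_{L+1}\big((\sigma_L^{-1}-u\sigma_L/z_L)\cdots(\sigma_1^{-1}-u\sigma_1/z_1)\,\tau_1\sigma_1\cdots\sigma_L\big).
\end{equation}
This is a transfer matrix of the Sklyanin type considered in \cite{Is,BR}, with boundary operator $\tau_1$ and with one of its two rows taken in the braid limit.

We write $T_a=T_{(1^a)}$. Then $T_0(u)=\phi(u)$ and $T_N(u)=\zeta\phi(q^2u)$, where $\zeta=q^{2|\mu|}$.

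\begin{prop}\label{fusion}
The operators $T_a(u)$ commute for all $a$ and $u$. With $T_{(s)}=0$ for $s<0$, they satisfy
\begin{gather}
\sum_{a=0}^N(-1)^aT_a(q^{2s-2}u)\,T_{(s-a)}(u)=0\qquad(0<s<n),\label{newton}\\
T_a(u)\,T_a(q^2u)=T_{a-1}(u)\,T_{a+1}(q^2u)+\phi(q^2u)\,T_{(2^a)}(u)\qquad(0<a<N).\label{hir0}
\end{gather}
These statements hold for complex $\theta_j$. For real $\theta_j$ we also have $T_W(u)^\dagger=T_{W^*}(\bar u)$, and so
\begin{equation}\label{adj}
T_a(u)^\dagger=\zeta^{-1}T_{N-a}(q^{-2}\bar u).
\end{equation}
\end{prop}

\begin{proof}
For generic $q$, $T_W(u)$ is a trace over an evaluation module of the quantum loop algebra of $gl_N$. Such traces are additive on exact sequences. They are multiplicative on tensor products, because the rear arc of one loop can be slid behind the other loop. Hence they obey the relations of the Grothendieck ring. This ring is commutative, and \eqref{newton} and \eqref{hir0} are the one-row and two-column cases of the Cherednik--Bazhanov--Reshetikhin determinant formula, which holds in it \cite{BaRe,KNS}.

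At our value of $q$ all the modules involved are tilting and deform to generic $q$. For $(s)$ this is because $[s]!\ne0$. The identities therefore specialize to $\cC$. The last statement follows from $O_J(W)^\dagger=O_J(W^*)$.
\end{proof}

Thus for real $\theta_j$ the $T_a(u)$ have an orthonormal basis of joint eigenvectors. We use the same letters for operators and for their eigenvalues.

We use the Fourier transform $\hat f(\xi)=\int f(x)e^{iN\xi x/\pi}dx$. For $l=1,2$ let
\[
\psi_l(x)=\tfrac1\pi\arg(1-q^{-l}e^{\gamma x}),\qquad K_l=\psi_l' .
\]
The function $\psi_l$ increases from $0$ to $1-l/n$, and $\psi_l(x)+\psi_l(-x)=1-l/n$. For $0<a<N$ let $\varrho_a(x)=\frac1{2\pi}\sin\frac{\pi a}N/(\cosh x-\cos\frac{\pi a}N)$. Then
\[
\hat K_l=\frac{\sinh(n-l)\xi}{\sinh n\xi},\qquad \hat\varrho_a=\frac{\sinh(N-a)\xi}{\sinh N\xi}.
\]

Let $\Sigma$ be the strip $-\pi\le\Im x\le0$. We need the pairs $(a,s)$ with $0<a<N$ and $s=0,1,2$, and also $(0,1)$ and $(N,1)$. For these, define $\kappa_{a,s}(x)$ by $\kappa_{a,s}(-\infty)=1$ and
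\begin{equation}\label{kappa}
\widehat{(\log\kappa_{a,s})''}=N\xi\;\frac{e^{N\xi}\cosh(n-a-s)\xi-\cosh(k+a-s)\xi}{\sinh N\xi\,\sinh n\xi}.
\end{equation}
The Fourier transform of $(\log|1-q^le^{\gamma x}|)''$ is $N\xi\cosh(n-l)\xi/\sinh n\xi$. The following properties can therefore be read off from \eqref{kappa}.
\begin{enumerate}
\item[(i)] $\kappa_{a,s}$ is holomorphic and free of zeros near $\Sigma$. For $\kappa_{1,1}$ this holds up to distance $2\pi/N$ from $\Sigma$. Moreover $(\log\kappa_{a,s})''=O(e^{-\gamma|\Re x|})$.
\item[(ii)] For real $x$, $|\kappa_{a,s}(x)|=|1-q^{a+s}e^{\gamma x}|$ and $|\kappa_{a,s}(x-i\pi)|=|1-q^{N-a+s}e^{\gamma x}|$.
\item[(iii)] $\kappa^+_{a,1}\kappa^-_{a,1}=\kappa_{a-1,1}\kappa_{a+1,1}=\kappa_{a,0}\kappa_{a,2}$, where $f^\pm(x)=f(x\pm i\pi/N)$.
\item[(iv)] On the real line, $(\arg\kappa_{1,1})'=2\pi K_1*\varrho_1-\pi K_2$.
\end{enumerate}
The normalized transfer matrices are
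\[
t_{a,s}(x)=T_{(s^a)}(q^{a-s}e^{\gamma x})\Big/\prod_j\kappa_{a,s}(x-\theta_j),\qquad t_a=t_{a,1},\qquad t=t_1 .
\]
We have $t_0=1$ and $t_N=\zeta$, and \eqref{hir0} becomes the Hirota relation
\begin{equation}\label{hir}
t_a^+t_a^-=t_{a-1}t_{a+1}+t_{a,0}\,t_{a,2},\qquad t_{a,0}(x)=\prod_j\frac{1-e^{x-\theta_j+i\pi a/N}}{1-e^{x-\theta_j-i\pi a/N}} .
\end{equation}
Note that $t_{a,0}$ is a Blaschke product for $\Sigma$.

\begin{prop}\label{bounds}
For all $L$, all real $\theta_j$ and all $x\in\Sigma$,
\begin{equation}\label{bd}
\|t_{a,s}(x)\|\le C,\qquad \|\partial_{\theta_j}t(x)\|\le Ce^{-\gamma|\Re x-\theta_j|}.
\end{equation}
\end{prop}

\begin{proof}
For $W=(s^a)$ the double braiding $M$ has eigenvalues among $q^{2s}$ and $q^{-2a}$. By (ii), the factor $(1-q^{a-s}e^{\gamma x}M)/\kappa_{a,s}(x)$ is therefore unitary for real $x$. By (i), its derivative is $O(e^{-\gamma|x|})$. So on the real line $t_{a,s}(x)$ is the partial trace of a product of unitary operators, and both bounds hold there, for all $a$ and $s$.

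Up to a phase, $t_{a,s}(x-i\pi)$ is the adjoint of $t_{N-a,s}(x)$. This gives the bounds on the lower edge of $\Sigma$. For fixed $L$ and $\theta_j$, the functions $t_{a,s}(x)$ and $e^{\pm\gamma(x-\theta_j)}\partial_{\theta_j}t(x)$ are bounded in $\Sigma$. The Phragm\'en--Lindel\"of principle completes the proof.
\end{proof}

To finish this section we evaluate $t$ at the inhomogeneities. Put $\beta=\frac{n-1}{nN}$ and $R_i(x)=(\sigma_i^{-1}-e^{\gamma x}\sigma_i)/\kappa_{1,1}(x)$. By (ii) and (iv), $R_i(x)$ is unitary for real $x$, and
\[
R_i(-\infty)=\sigma_i^{-1},\qquad R_i(0)=-e^{i\pi\beta},\qquad R_i(\infty)=e^{2\pi i\beta}\sigma_i,\qquad R_i(x)R_i(-x)=e^{2\pi i\beta}.
\]
Since $\Tr_{L+1}\sigma_L=q^N$, formula \eqref{TV} gives the unitary scattering operators
\begin{equation}\label{S}
t(\theta_j)=-q^Ne^{i\pi\beta}R_{j-1}(\theta_j-\theta_{j-1})\cdots R_1(\theta_j-\theta_1)\,U\,R_{L-1}(\theta_j-\theta_L)\cdots R_j(\theta_j-\theta_{j+1}).
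\end{equation}
In the product $t(\theta_1)\cdots t(\theta_L)$ the $R$-matrices cancel in pairs. This product is thus a constant multiple of the central element $U^L=\tau_1\cdots\tau_L$, and does not depend on the $\theta_j$.

When all $\theta_j=0$, differentiating \eqref{TV} gives $t'(0)t(0)^{-1}=\sum_{i=0}^{L-1}R_i'(0)/R_i(0)$. Using (iv) we find
\begin{equation}\label{energy}
H=L\,e_\infty+v\,\ve,\qquad \ve=i\,t'(0)\,t(0)^{-1},
\end{equation}
where
\begin{equation}\label{ve}
v=\frac{2n}N\sin\frac\pi n,\qquad e_\infty=-\frac{vN}\pi\int_\RR\frac{\sinh(n-1)\xi\,\sinh(N-1)\xi}{\sinh n\xi\,\sinh N\xi}\,d\xi .
\end{equation}

\section{Eigenvalues of transfer matrices and paths}

In this section we attach a path to every joint eigenvalue, and express the phases of the scattering operators through its heights.

\begin{thrm}\label{simple}
For $\theta_1<\ldots<\theta_L$, the joint spectrum of the $T_a(u)$ on $\cV^L_{\mu\lambda}$ is simple.
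\end{thrm}

For rational spin chains, statements of this kind are proved by means of the Wronski map \cite{MTV,CLV}. At a root of unity we use instead the link between truncated functional relations and Grassmannians (cf.\ \cite{Vo}). Identify $\CC^n$ with the space of sequences satisfying $y_{s+n}=(-1)^{N-1}y_s$. The shift of sequences generates an action of $\ZZ_n$ on the Grassmannian ${\rm Gr}={\rm Gr}(N,\CC^n)$. Let $\ZZ_n$ act on $\PP^1$ by $u\mapsto q^2u$, and let $\mathcal X$ be the space of equivariant maps $\PP^1\to{\rm Gr}$ of degree $L$. The proof of the theorem rests on the following lemma.

\begin{lemma}\label{grass}
{\rm(a)} The space $\mathcal X$ is smooth, of pure dimension $L$.

{\rm(b)} Let the $z_j$ be complex numbers with distinct moduli. For any joint eigenvalue, the solutions of
\begin{equation}\label{rec}
\sum_{a=0}^N(-1)^aT_a(q^{2s-2}u)\,y_{s-a}=0\qquad(s\in\ZZ)
\end{equation}
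in $\CC^n$ form a subspace $\Phi(u)$ of dimension $N$, and $\Phi\in\mathcal X$. One of the Pl\"ucker coordinates of $\Phi$ with consecutive indices is $\phi(u)$.
\end{lemma}

\begin{proof}
(a) The tangent bundle of ${\rm Gr}$ is globally generated. Hence the space of all maps is smooth, and so is its fixed locus $\mathcal X$. The tangent space at $\Phi$ consists of the invariant sections of $\Phi^*T{\rm Gr}$, a bundle of rank $Nk$ and degree $nL$.

A $\ZZ_n$-equivariant bundle on $\PP^1$ is a sum of equivariant line bundles, as one sees by averaging a splitting of its Harder--Narasimhan filtration. A summand of degree $d\ge0$ has $1+(d-w_0-w_\infty)/n$ invariant sections, where $w_0,w_\infty\in[0,n)$ are its weights at $0$ and $\infty$. At a fixed point of ${\rm Gr}$ the weights are the residues of $i-j$ with $i\in I$, $j\notin I$, for some $N$-element subset $I\subset\ZZ_n$. Their sum is $nNk/2$. The dimension is therefore $Nk+L-Nk=L$.

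(b) For $k<s<n$ the object $(s)$ is zero in $\cC$, so $T_{(s)}=0$. Since $(k)\otimes V$ is simple, $T_{(k)}(u)$ is a constant multiple of $\phi(q^{-2}u)$. Take $u$ generic, and consider the solution of \eqref{rec} with $(y_{1-N},\ldots,y_0)=(0,\ldots,0,\phi(u))$. By \eqref{newton}, $y_s=T_{(s)}(u)$ for $0\le s<n$. Equation \eqref{rec} with $s=n$ now shows that $(y_{k+1},\ldots,y_n)$ is a constant multiple of the initial data.

Replacing $u$ by $q^{2j}u$, $0\le j<N$, gives $N$ independent solutions with the same multiplier. At $u=0$ the characteristic roots of \eqref{rec} are $q^{2\ell_i(\mu)}$, so the multiplier is $(-1)^{N-1}$. Thus the $n\times n$ system \eqref{rec} has rank $k$ for generic $u$.

For any $u$, at most one of the $n$ leading coefficients $\phi(q^{2s-2}u)$ vanishes. At $u=\infty$ we first divide by $u^L$. Some $k$ consecutive equations then determine $y$ from $N$ consecutive values. So the rank is $k$ everywhere, and at every point some consecutive Pl\"ucker coordinate of $\Phi$ is nonzero. By \eqref{rec}, these coordinates are proportional to $\zeta^s\phi(q^{2s}u)$, and these polynomials have no common zero. It follows that $\Phi$ has degree $L$. Equivariance is clear.
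\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
Fix a point $z^0$ of the real chamber and a joint eigenvalue there, with map $\Phi^0$. The pairs consisting of a nearby complex point $z$ and a nearby joint eigenvalue form an analytic set of dimension $L$. Lemma \ref{grass} maps this set injectively to $\mathcal X$, since $\Phi$ determines $\phi$ and the $T_a$. As $\mathcal X$ is smooth of dimension $L$, the image contains a neighbourhood of $\Phi^0$.

The operators at $z^0$ are normal. Hence the nearby eigenvalues at $z$ differ from the given one by $O(|z-z^0|)$. The Pl\"ucker coordinates of $\Phi$ are determined by their values at $L+1$ generic points, where they are regular functions of the coefficients of the $T_a$. We conclude that
\[
|\Phi-\Phi^0|=O(|z(\Phi)-z^0|)
\]
for all $\Phi$ near $\Phi^0$. So the map $\Phi\mapsto z(\Phi)$ has an invertible differential at $\Phi^0$, and is locally injective. This means that the eigenvalue does not split when $z$ varies. (Compare the unramifiedness of real fibered morphisms \cite{KS}.)

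The number of distinct joint eigenvalues is therefore constant on the chamber. When all gaps $\theta_{j+1}-\theta_j$ tend to infinity, \eqref{S} gives
\begin{equation}\label{GT}
t(\theta_j)\to-q^Ne^{2\pi i\beta(j-1/2)}\,\tau_j .
\end{equation}
Since the $\tau_j$ separate the paths, the spectrum is simple.
\end{proof}

The joint eigenvalues thus form real analytic branches on the chamber, and \eqref{GT} labels the branches by paths. The operators $t_a(x+\theta_j)$ depend continuously on the gaps in the cube $[0,\infty]^{L-1}$. Each branch extends continuously to this cube, because its set of limit values at a boundary point is finite and connected. In particular, the eigenvalues of the homogeneous chain are labelled by paths, with the correct multiplicities.

As $\theta_L\to\infty$, a branch becomes the branch of the path with its last step removed. As $\theta_1\to-\infty$, the function $t$ becomes $e^{2\pi i\beta}$ times that of the path with its first step removed.

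On a given branch write $t(\theta_j)=e^{-i\delta_j}$, where the $\delta_j$ are continuous on the cube and coincide at the homogeneous point. Then $\delta_j=\delta_{j+1}$ whenever $\theta_j=\theta_{j+1}$, and
\begin{equation}\label{sum}
\delta_1+\ldots+\delta_L\quad\text{is constant.}
\end{equation}
Let $\delta_j^\infty$ be the value of $\delta_j$ when all gaps are infinite. By continuity, $\delta_L=\delta_L^\infty$ as soon as the last gap is infinite, and $\delta_1=\delta_1^\infty$ as soon as the first one is.

\begin{prop}\label{phases}
For any real $\alpha$ with $e^{-iN\alpha}=\zeta$, there is a height sequence of the path such that
\begin{equation}\label{dj}
\frac{\delta_j^\infty-\alpha}{2\pi}=\frac{D_j}N+g(\mu^j)-g(\mu^{j-1}).
\end{equation}
\end{prop}

\begin{proof}
Define $D_j$ by \eqref{dj}. From \eqref{g},
\[
g(\mu^j)-g(\mu^{j-1})=\frac{\rho_{i_j}}N-\frac1n\Big(b_j+\frac N2-\frac{|\mu|+j-1/2}{N}\Big).
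\]
Comparison with \eqref{GT} shows that $D_j$ is an integer, congruent modulo $N$ to $i_j-j$ plus a constant. Write $D_{j+1}-D_j=i_{j+1}-i_j-1+Nw$ with $w\in\ZZ$. Then
\begin{equation}\label{win}
\frac{\delta_{j+1}^\infty-\delta_j^\infty}{2\pi}+\beta=w+\frac{b_j-b_{j+1}}n .
\end{equation}

For $l\ne j$ the variable $\theta_l$ occurs in a single factor of \eqref{S}. First order perturbation theory and (iv) give
\[
(K_1*\varrho_1-K_2)(\theta_j-\theta_l)\le-\frac{1}{2\pi}\,\partial_{\theta_l}\delta_j\le(K_1*\varrho_1)(\theta_j-\theta_l).
\]
Let the $j$-th gap grow from $0$ to $\infty$, with the other gaps large, and then send the other gaps to infinity. Integrating these bounds shows that the left side of \eqref{win} lies in $[\frac1n,1-\frac1n]$.

Now $b_j-b_{j+1}$ lies in $(0,n)$ if $i_{j+1}>i_j$, and in $(-n,0)$ otherwise. Hence $w=0$ in the first case and $w=1$ in the second. This is \eqref{D}.
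\end{proof}

\section{Energies of the ground paths}

In this section $L$ is a multiple of $N$. We consider the ground path which starts at $\mu=r\in P_{k-1}$ with a step in the first row.

\begin{thrm}\label{ground}
For the corresponding eigenvalue of the homogeneous chain, $L\ve/2\pi\to2h_r$ as $L\to\infty$.
\end{thrm}

Before proving this we show that the eigenvalue has real Bethe roots with consecutive quantum numbers. Put $m_a=(N-a)L/N$ and $\nu_a=\ell_a(r)-\ell_{a+1}(r)$. Given real numbers $x_{a,1}<\ldots<x_{a,m_a}$ for $0<a<N$, set $x_{0,j}=\theta_j$ and
\[
Z_a(x)=\sum_i\psi_1(x-x_{a-1,i})+\sum_i\psi_1(x-x_{a+1,i})-\sum_i\psi_2(x-x_{a,i})-\frac{\nu_a}n .
\]
Then $Z_a(-\infty)=-\nu_a/n$ and $Z_a(\infty)=m_a-\nu_a/n$. Let $Q_a(u)=\prod_i(1-ue^{-\gamma x_{a,i}})$.

\begin{lemma}\label{bethe}
Let $\theta_j=sj$ with $s\ge0$. There are real numbers $x_{a,i}$, ordered as above, such that
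\begin{equation}\label{BE}
Z_a(x_{a,i})=i-\tfrac12,\qquad T_1(u)=q^{2\ell_1(r)}\phi(q^2u)\frac{Q_1(u/q)}{Q_1(qu)}+\phi(u)F(u),
\end{equation}
where $F$ is regular for $u>0$.
\end{lemma}

\begin{proof}
{\it Step 1. Polynomial solutions.} Consider solutions $f\in u^{\rho_1}\CC[u^{\pm1}]$ of
\begin{equation}\label{TQ}
\sum_{a=0}^N(-1)^aT_a(u)f(q^{N+1-2a}u)=0 .
\end{equation}
They correspond to solutions $y_l=f(q^{N-1+2l}u)$ of \eqref{rec}. Split the pullback by $\Phi$ of the tautological bundle into equivariant line bundles. This gives solutions $f_1,\ldots,f_N$ with $\ord_0f_i=\ell_i(\mu)$ and $\sum_i(\deg f_i-\ord_0f_i)=L$.

Let $s\to\infty$, and let $f$ be any solution whose exponents lie in a bounded range. Along a subsequence, we can choose a circle between $z_j$ and $z_{j+1}$, far from both, on which $f$ is asymptotic to a multiple of a monomial $u^{e_j}$. The $e_j$ do not decrease, and $e_0=\ord_0f$, $e_L=\deg f$. On this circle \eqref{TQ} tends to an equation with constant coefficients and characteristic roots $q^{2\ell_i(\mu^j)}$. So $e_j$ is congruent modulo $n$ to one of the $\ell_i(\mu^j)$.

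A step in row $i$ makes the previous residue of $\ell_i$ unavailable. By induction, $e_0\ge\ell_i(\mu)$ implies $e_j\ge\ell_i(\mu^j)$ for all $j$. The same argument shows that a strict inequality, once it occurs, persists.

Applying this to the $f_i$ and summing the degrees, we see that $e_j=\ell_i(\mu^j)$ for $f_i$. We also see that for large $s$, $f_i$ is the only solution, up to scale, with exponents in $[\ell_i(\mu),\ell_i(\lambda)]$. By \eqref{adj} it may be taken real. Since it solves a linear system that is analytic in $s$, it extends to an analytic family of real solutions for all $s>0$.

{\it Step 2. Large $s$.} Put $\cQ_a(u)=\det\big(f_{a+i}(q^{N-a+1-2j}u)\big)_{i,j=1}^{N-a}$. Let $Q_a$ be the quotient of $\cQ_a$ by its lowest term. It is a real polynomial of degree $m_a$, and $Q_0=\phi$. The standard identities for Casorati determinants (see e.g.\ \cite{KNS}) give
\begin{equation}\label{DVF}
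\frac{T_1(u)}{\phi(u)}=\sum_{a=1}^N\frac{\cQ_{a-1}(q^{a+1}u)\,\cQ_a(q^{a-2}u)}{\cQ_{a-1}(q^{a-1}u)\,\cQ_a(q^au)},
\end{equation}
and, at each root $y$ of $Q_a$,
\begin{equation}\label{QQ}
\cQ_{a-1}(qy)\cQ_a(q^{-2}y)\cQ_{a+1}(qy)=-\cQ_{a-1}(y/q)\cQ_a(q^2y)\cQ_{a+1}(y/q).
\end{equation}
When the roots are positive, \eqref{DVF} implies the second formula in \eqref{BE}, and \eqref{QQ} says that $Z_a(x_{a,i})\in\ZZ+\frac12$.

Consider the $j$-th step. Let $i$ be its row, and write $\ell_a=\ell_a(\mu^{j-1})$. On the scale of $z_j$, after normalization, $f_b\to u^{\ell_b}$ for $b\ne i$ and $f_i\to u^{\ell_i}(1-\eta u)$. Thus $Q_a$ has one root on this scale if $a<i$, and none otherwise. The reciprocal of this root tends to
\[
\eta\prod_{b>a,\ b\ne i}\frac{[\ell_b-\ell_i-1]}{[\ell_b-\ell_i]} .
\]
All factors in the product are positive, and for $a=0$ the root is $z_j$. Hence for large $s$ all roots are positive and simple.

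Denote the new roots by $e^{\gamma x_a}$, and let $m'_a$ be the number of roots of $Q_a$ coming from earlier steps. For our path, $m'_{a-1}+m'_{a+1}-2m'_a$ is $1$ if $a=i-1$ and $0$ otherwise. It follows that $Z_a(x_a)-m'_a-\frac12\to y_a-y_{a+1}$, where
\[
y_a=\lim\psi_1(x_a-x_{a-1})-\frac{\ell_a-\ell_i-1}n\quad(a<i),\qquad y_i=0 .
\]
These differences are integers and $|y_a|<1$. So all $y_a$ vanish, and \eqref{BE} holds for large $s$.

{\it Step 3. Continuation.} The coefficients of $Q_a$ are meromorphic in $s>0$, and \eqref{DVF} and \eqref{QQ} persist. Suppose that the roots are positive and satisfy \eqref{BE} for all $s>s_0$. They cannot collide as $s\to s_0$, since the $Z_a$ have bounded derivatives.

Suppose that, along a subsequence, exactly $d_a$ of the numbers $x_{a,i}$ tend to $+\infty$. Add up their equations, and use $\psi_l(x)+\psi_l(-x)=1-l/n$. In the limit we obtain
\[
(n-1)(d,d)/2=(d,r+\rho),
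\]
where $d$ is the element of the root lattice with coordinates $d_a$ in the basis of simple roots. Escape to $-\infty$ gives the same equation with the opposite sign. But $\ell_1(r)-\ell_N(r)\le n-2$, so $|(d,r+\rho)|\le(n-2)(d,d)/2$. Hence $d=0$.

The roots therefore have distinct finite limits at $s_0$. If $s_0>0$, they stay positive and simple for slightly smaller $s$. So the statement holds for all $s\ge0$.
\end{proof}

The remaining computation follows the counting function method of \cite{dVW}. The bound in Step 1 below is what allows us to control its error terms.

\begin{proof}[Proof of Theorem \ref{ground}]
Take $s=0$. Let $\cN_a(x)$ be the number of $x_{a,i}\le x$, and put $w_a=\cN_a-Z_a$. At each root $w_a$ jumps from $-\frac12$ to $\frac12$, so $w_a^2$ is continuous. Also $w_a(\pm\infty)=\nu_a/n$, and
\begin{equation}\label{lin}
\cN_a+K_2*\cN_a-K_1*(\cN_{a-1}+\cN_{a+1})=w_a-\nu_a/n .
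\end{equation}

{\it Step 1. The $w_a$ are bounded.} Let $K$ be the kernel with
\[
\hat K=\frac{\hat K_2}{1+\hat K_2}=\frac{\sinh(n-2)\xi}{2\cosh\xi\,\sinh(n-1)\xi}.
\]
It is positive and has mass $\frac{n-2}{2(n-1)}$. The function $\hat K_1/(1+\hat K_2)=1/(2\cosh\xi)$ is also the transform of a positive kernel. So \eqref{lin} shows that $Z_a+K*w_a$ is nondecreasing. Compare $w_a(x)$ with its limits at the neighbouring roots, or at $\pm\infty$. This gives $\sup|w_a|\le1+\frac{n-2}{n-1}\sup|w_a|$, that is, $|w_a|\le n-1$.

{\it Step 2. Linear equations.} Let $I$ be the adjacency matrix of the Dynkin diagram $A_{N-1}$, and define $G$ by
\[
1+\hat G=\frac{\sinh n\xi}{\sinh(n-1)\xi}\,(2\cosh\xi-I)^{-1}.
\]
Then $G$ is a symmetric matrix of even Schwartz functions. Solving \eqref{lin} gives
\begin{equation}\label{Zp}
Z_a'=L\varrho_a+\sum_bG'_{ab}*w_b .
\end{equation}
Likewise, \eqref{BE} and (iv) give $\arg t(x)={\rm const}+2\pi\sum_a(\varrho_a*w_a)(x)+O(x^L)$ near $x=0$. Hence
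\begin{equation}\label{epsw}
\ve=2\pi\sum_a\int\varrho_a'w_a\,dx .
\end{equation}

By Step 1, the sum in \eqref{Zp} and its derivative are bounded uniformly in $L$. So for $|x|\le Y=\frac23\log L$ we have $Z_a'\sim L\varrho_a$, and $w_a$ is the sawtooth $\lfloor Z_a+\frac12\rfloor-Z_a$. In particular, $w_a\to0$ and $w_a^2\to\frac1{12}$ weakly.

{\it Step 3. The limit.} Put $\chi=\tanh(x/2)$ and $f=\varrho_a'+\chi\varrho_a$. Then $f$ and $f'$ are $O(e^{-2|x|})$. The region $|x|>Y$ contributes $o(1/L)$ to $\int fw_a$. On $|x|\le Y$ we use $w_a\,dZ_a=-d(w_a^2/2-1/24)$ and integrate by parts. The functions $L(f/Z_a')'$ converge pointwise and are $O(e^{-|x|})$. By weak convergence, this region contributes $o(1/L)$ too. Thus \eqref{Zp} and \eqref{epsw} give
\[
\frac{L\ve}{2\pi}=-\sum_a\int\chi w_a\,dZ_a+\sum_{a,b}\int\chi w_a\,(G'_{ab}*w_b)\,dx+o(1).
\]

For the first sum,
\[
-\int\chi w_a\,dZ_a=\int\chi\,d(w_a^2/2)=\frac{\nu_a^2}{n^2}-\frac12\int\chi'w_a^2\,dx\ \to\ \frac{\nu_a^2}{n^2}-\frac1{12}.
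\]
In the second sum we use that $G'$ is odd. We cut off the integral at $|x|=Y'$, symmetrize, and let $Y'\to\infty$. The result is
\[
\frac{\nu^T\hat G(0)\nu}{n^2}+\frac12\iint\big(\chi(x)-\chi(y)\big)\,w(x)^TG'(x-y)\,w(y)\,dx\,dy,
\]
where the first term comes from the two ends of the cutoff. The kernel of the double integral is integrable on $\RR^2$, so the double integral tends to zero. Finally $\nu^T(2-I)^{-1}\nu=\|r+\rho\|^2$. The limit is therefore $\|r+\rho\|^2/(n(n-1))-(N-1)/12=2h_r$.
\end{proof}

\section{The conformal spectrum}

We now come to the main result.

\begin{thrm}\label{main}
Let $N,k\ge2$ and $\mu,\lambda\in P_k$. Let $E_0\le E_1\le\ldots$ be the eigenvalues of $H$ on $\cV^L_{\mu\lambda}$, and let $x_0\le x_1\le\ldots$ be the eigenvalues of $L_0\otimes1+1\otimes L_0$ on
\[
\bigoplus_{r\in P_{k-1}}\cM_{r,\lambda}\otimes\cM_{r,\mu},
\]
both counted with multiplicity. Then for every $i$, as $L\to\infty$ with $L\equiv|\lambda|-|\mu|\pmod N$,
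\begin{equation}\label{conf}
E_i=L\,e_\infty+\frac{2\pi v}L\Big(x_i-\frac c{12}\Big)+o(L^{-1}),
\end{equation}
with $v$ and $e_\infty$ given by \eqref{ve}.

Moreover, let $\tilde U=(-e^{i\pi\beta})^Lq^{N-2|\mu|/N}U$ be the normalized translation. The states can be matched so that $\tilde U^N=e^{-2\pi iN(\Delta-\bar\Delta)/L}$ on the state with conformal weights $(\Delta,\bar\Delta)$.
\end{thrm}

We postpone the proof until after two lemmas. The first replaces the usual analyticity assumption. It shows that an eigenvalue of small energy has no zeros in a long rectangle. Put
\[
X=(1-\gamma/4)\log L .
\]
We call a quantity {\it negligible} if it is $O(L^{-m})$ for every $m$.

\begin{lemma}\label{barrier}
Consider a chain with $L$ inhomogeneities equal to $0$ and at most one further real inhomogeneity, with $L$ large. For any joint eigenvalue, $\ve=it'(0)/t(0)$ is real and $\ve\ge-C/L$.

There is $c_0>0$ such that, if $\ve\le c_0e^{-X}$, then the following hold.

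{\rm(a)} For real $y$, $|t'(y)|\le C+C(|\ve|+L^{-1})e^{|y|}$.

{\rm(b)} For $x\in\Sigma$ with $|\Re x|\le X$ we have $|t(x)|\ge\frac12$. There, up to an error which is negligible together with its first derivatives,
\begin{equation}\label{four}
i\log t(x)=A_0+\sum_{l\ge1}(A_le^{lx}-B_le^{-lx}).
\end{equation}
The coefficients are real, and $|A_l|,|B_l|\le Ce^{-l(X+1)}$ for $l\ge1$.

{\rm(c)} $A_0=\alpha+O(e^{-2X})$ for some $\alpha$ with $e^{-iN\alpha}=\zeta$.
\end{lemma}

\begin{proof}
We may assume $\ve\le c_0e^{-X}$ throughout. By \eqref{hir} and \eqref{bd},
\begin{equation}\label{app}
t_a^+t_a^-=t_{a-1}t_{a+1}+O\big(\exp(-c_1Le^{-|\Re x|})\big)\qquad\text{for}\quad \tfrac\pi N\le-\Im x\le\pi-\tfrac\pi N .
\end{equation}

{\it Step 1. The Poisson--Jensen formula.} Let $\bar t(x)=\overline{t(\bar x)}$. By \eqref{S}, the function $t\bar t-1$ vanishes at every $\theta_j$. Letting the $\theta_j$ merge, we see that it vanishes to order $L$ at $0$. It is at most $C^L$ in a fixed disc about $0$. Hence $\log|t(y)|=O(y^2)$ for small real $y$, uniformly in $L$. In particular $\ve$ is real, and it is the inward normal derivative of $-\log|t|$ at $0$.

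Write $\log|t|=v^+-v^-$ in $\Sigma$, where $v^+$ is the Poisson integral of the boundary values of $\log^+|t|$. Then $v^-$ is nonnegative and superharmonic. Let $M^\pm$ be the inward normal derivatives of $v^\pm$ at $0$, and put
\[
M=M^++M^-=\ve+2M^+,\qquad m(y)=1+Me^{|y|}.
\]
The estimate near $0$ and \eqref{bd} give $M^+\le C$, and so $M\le C$.

Consider the Green function of $\Sigma$ with pole $w$, at distance $d$ from the boundary. Its normal derivative at $0$ is at least $de^{-|\Re w|}/C$. Its integral over a horizontal segment of bounded length near $\Re x=y$ is at most $Cde^{-|\Re w-y|}$. The Poisson kernels are limiting cases. By the Riesz representation,
\begin{equation}\label{L1}
\int\big|\log|t|\big|\le CMe^{|y|}
\end{equation}
over every such segment in $\Sigma$.

{\it Step 2. Beyond the edges.} The right side of \eqref{hir} is bounded on all of $\Sigma$. Thus $|t(x)|\le C/|t(x-2\pi i/N)|$ for $0\le\Im x\le\pi/N$, and similarly below the lower edge. By \eqref{L1} and the sub-mean value inequality, $\log|t(x)|\le Cm(\Re x)$ within distance $\pi/2N$ of $\Sigma$.

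Since $|t|\le C$ on the real line, the two-constants theorem gives $|t|\le C$ within distance $1/(Cm(y))$ of a real point $y$. By Cauchy's estimate,
\begin{equation}\label{bern}
|t'(y)|\le Cm(y).
\end{equation}

{\it Step 3. Unitarity on the edges.} Suppose that $y$ satisfies
\begin{equation}\label{cond}
m(y)\le c_2Le^{-|y|},
\end{equation}
with $c_2$ small. We claim that $\int\log^-|t_a|\le Cm(y)$ over horizontal segments near $y$, for every $a$. For $a=1$ this is \eqref{L1}. If it holds for $a$, then \eqref{app} gives a point near $y$ on the middle line of $\Sigma$ at which $|t_{a+1}|\ge e^{-Cm(y)}$. Since $t_{a+1}$ is bounded, the Riesz representation gives the claim for $a+1$.

For real $x$ near $y$, put $x_a=x-i\pi a/N$. Multiply the relations \eqref{app} for $t_a$ at $x_a$, over $0<a<N$. Since $t_{N-1}(x-i\pi)=\zeta\,\overline{t(x)}$, we obtain
\[
\big(|t(x)|^2-1\big)\prod_{a=1}^{N-2}t_a(x_{a+1})\,t_{a+1}(x_a)=O\big(\exp(-c_1Le^{-|x|})\big).
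\]
By the claim, the product over $a$ has modulus at least $e^{-Cm(y)}$ on half of the interval $[y-1,y+1]$. By Step 2, $|t\bar t-1|\le e^{Cm(y)}$ in a fixed complex neighbourhood of this interval. If $c_2$ is small enough, the two-constants theorem gives
\begin{equation}\label{unit}
|t\bar t-1|\le\exp(-c_3Le^{-|y|})
\end{equation}
in a fixed complex neighbourhood of $y$. Taking $x_a=x-i\pi+i\pi a/N$ instead gives the same estimate for the analytic continuation of $|t(x-i\pi)|^2-1$.

{\it Step 4. The mass is small.} We insert \eqref{unit} into the Poisson integral for $M^+$, using near $0$ that $t\bar t-1$ has a double zero. The points satisfying \eqref{cond} contribute $O(1/L)$. At all other points $e^{-|y|}\le C/L+C\sqrt{M/L}$, and $|t|\le C$. Therefore
\[
M=\ve+2M^+\le\ve+C/L+C\sqrt{M/L},\qquad\text{whence}\qquad 0\le M\le2\ve+C/L .
\]
This proves the lower bound on $\ve$. Together with \eqref{bern} it proves (a).

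{\it Step 5. The expansion.} For $|y|\le X+3$ we now have $Me^{|y|}\le Cc_0$. By Step 2, $t$ is then uniformly bounded in a neighbourhood of this part of $\Sigma$. If $c_0$ is small, \eqref{L1} and Montel's theorem show that $|t|$ is close to $1$ there, up to and including the edges.

So $\log|t|$ is a bounded harmonic function. By \eqref{unit}, its boundary values on the two edges are negligible, along with their derivatives. After subtracting a negligible harmonic function, it vanishes on the edges for $|\Re x|\le X+2$. It then extends by odd reflection to a bounded $2\pi i$-periodic harmonic function. Its Fourier series gives (b).

{\it Step 6. The constant term.} Let $\tilde t$ be the periodic function defined by the right side of \eqref{four}, and put
\[
\tilde t_a(x)=\prod_{j=1}^a\tilde t\big(x+i\pi(a+1-2j)/N\big).
\]
These functions satisfy \eqref{app} without the error term. We show by induction that $t_a-\tilde t_a$ is negligible on compact subsets of the interior of $\Sigma$. For $a=1$ this holds up to the edges, which is what is needed when $N=2$. If it holds for $a-1$ and $a$, then \eqref{app} gives it for $a+1$ on bounded segments of the middle line. Boundedness and the two-constants theorem extend it to compact subsets.

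Thus $\tilde t_N(-i\pi/2)-\zeta$ is negligible. In $\log\tilde t_N$ the terms with $l=1$ cancel, and (c) follows.
\end{proof}

We call an eigenvalue {\it low} if $\ve\le c_0e^{-X}$. For a low eigenvalue, let $\delta$ be the common phase $\delta_j$ of the sites at $0$, and choose the logarithm in \eqref{four} accordingly. Then
\begin{equation}\label{AB}
\ve=A_1+B_1+O(e^{-2X}),\qquad \delta=\alpha+A_1-B_1+O(e^{-2X}),
\end{equation}
and $Le^{-2X}\to0$. The number $\alpha$ singles out a height sequence through \eqref{dj}. We call these heights {\it normalized}. For a path $p$ from $\mu$ to $\lambda$ which is low at the homogeneous point, we put
\[
\cR(p)=\frac{LA_1}{2\pi}-g(\lambda),\qquad \cL(p)=\frac{LB_1}{2\pi}-g(\mu).
\]
By \eqref{sum}, \eqref{dj} and \eqref{AB},
\begin{equation}\label{RL}
\frac{L\ve}{2\pi}=\cR+\cL+g(\lambda)+g(\mu)+o(1),\qquad \frac1N\sum_jD_j=\cR-\cL+o(1).
\end{equation}
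The second lemma describes the removal of one site.

\begin{lemma}\label{remove}
Let $p$ be a path of length $L+1$, and let $p'$ be $p$ with its last step removed. Suppose that $L\ve$ stays bounded as $L\to\infty$ for one of the two paths. Then both are low, their normalized heights agree on the common steps, and
\[
\cR(p)=\cR(p')+D_{L+1}/N+o(1),\qquad \cL(p)=\cL(p')+o(1).
\]
The same holds when the first step is removed, with
\[
\cR(p)=\cR(p')+o(1),\qquad \cL(p)=\cL(p')-D_1/N+o(1).
\]
\end{lemma}

\begin{proof}
Keep $L$ inhomogeneities at $0$, and let the last one, $\theta$, run over $[0,\infty]$. This joins the eigenvalue of $p$ to that of $p'$. Consider an interval of values of $\theta$ on which the eigenvalue is low, and write $[\,\cdot\,]$ for the change of a quantity between two of its points. The number $\alpha$ is constant on the interval.

By \eqref{four}, up to negligible terms,
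\[
A_1e^{y}+B_1e^{-y}=-\frac2\pi\int_0^\pi\log|t(y-i\eta)|\,\sin\eta\,d\eta\qquad(|y|\le X).
\]
The eigenvectors are orthonormal, so the second bound in \eqref{bd} applies to the eigenvalues as well. Since $|t|\ge\frac12$, the change of the left side is at most $C\int e^{-\gamma|y-\theta|}d\theta$. Taking $y=\pm X$ and recalling that $\theta\ge0$, we find
\begin{equation}\label{dB}
L\,[B_1]=O(Le^{-(1+\gamma)X})=O(L^{-\gamma/2}).
\end{equation}
Within the range $\theta\ge\log L$ we also find $L[A_1]=O(L^{\gamma(1-\gamma)/4})$. So $L[\ve]$ obeys the same bound in that range.

For $\theta\le\log L$ we use conservation of momentum. By \eqref{sum}, $L[\delta]=-[\delta_{L+1}]$. Then \eqref{AB} and \eqref{dB} give
\[
L[\ve]=-[\delta_{L+1}]+o(1).
\]
Now $e^{-i\delta_{L+1}}=t(\theta)$. Lemma \ref{barrier}(a) and \eqref{bd} show that the derivative of $\delta_{L+1}$ is at most $C+C|\ve|e^\theta$ in absolute value. Since $\int_0^{\log L}e^\theta d\theta\le L$, Gronwall's inequality shows that $L|\ve|$ grows across this range, in either direction, by at most a constant factor and an additive term $O(\log L)$.

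Start from the endpoint at which $L\ve$ is bounded. The two estimates show that $L\ve=o(L^{\gamma/4})$ for as long as the eigenvalue is low. But being low means $L\ve\le c_0L^{\gamma/4}$. By continuity, the eigenvalue is low for all $\theta$.

Comparing the two endpoints in \eqref{sum}, and using \eqref{AB}, we get
\[
(L+1)(A_1-B_1)\big|_{\theta=0}=L(A_1-B_1)\big|_{\theta=\infty}+\delta^\infty_{L+1}-\alpha+o(1).
\]
With \eqref{dB} and \eqref{dj}, this is the first statement. For the second we let the first inhomogeneity run over $[-\infty,0]$. The roles of $A_1$ and $B_1$ are then interchanged. The limiting factor $e^{2\pi i\beta}$ shifts $\alpha$ and all the phases by the same amount, so it does not affect the heights.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Call a path {\it $m$-regular} if it has a height sequence with $D_j=0$ for $m<j\le L-m$. For large $L$, such a path amounts to a type $r\in P_{k-1}$ and a pair of half-infinite paths as in Section 2.2. One of them ends at $\lambda$, the other starts at $\mu$, and each has nonzero heights on at most $m$ steps. Let $\Delta$ and $\bar\Delta$ be the eigenvalues of $L_0$ that Proposition \ref{paths} assigns to them.

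{\it Step 1. Regular paths have the predicted energy.} Fix $m$. An $m$-regular path is obtained from a ground path of the kind treated in Section 5 by adding a bounded number of steps at the two ends. By Theorem \ref{ground}, this ground path is low. Its normalized heights are constant. They vanish by \eqref{RL}, because $\cR-\cL=O(Le^{-X})=o(L)$. Hence both $\cR$ and $\cL$ tend to $h_r-g(r)$.

We now add the steps one at a time, using Lemma \ref{remove}. By \eqref{L0} and \eqref{RL}, the result is
\begin{equation}\label{final}
\frac{L\ve}{2\pi}=\Delta+\bar\Delta-\frac c{12}+o(1).
\end{equation}

{\it Step 2. There are no other states.} Fix $E$, and let $p$ be any path with $L\ve\le E$. If its last normalized height is positive, remove the last step. If its first normalized height is negative, remove the first step. Repeat this for as long as possible.

By Lemma \ref{remove}, each removal lowers $\cR+\cL$ by at least $1/N-o(1)$. By Lemma \ref{barrier} and \eqref{RL}, $\cR+\cL$ is bounded below, since $g$ takes finitely many values. So the process stops after at most $m=m(E)$ removals. At that point the first height is nonnegative and the last is nonpositive. Heights do not decrease along a path, so all remaining heights vanish. Thus $p$ is $m$-regular.

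Only finitely many pairs of half-infinite paths have $\Delta+\bar\Delta$ below a given bound. Steps 1 and 2, together with \eqref{energy}, therefore prove \eqref{conf}.

Finally, summing \eqref{dj} and using \eqref{sum} gives the exact relation $\delta-\alpha=2\pi(\Delta-\bar\Delta)/L$. By \eqref{S}, $\tilde U^N=\zeta^{-1}t(0)^N=e^{-iN(\delta-\alpha)}$. This proves the last statement.
\end{proof}

The periodic RSOS chain acts on closed paths in $P_k$, with the local rule \eqref{rep} applied at every position of the ring.

\begin{crl}
Let $L\to\infty$ through multiples of $N$. Then \eqref{conf} holds for the periodic RSOS chain, where the $x_i$ are the scaling dimensions of $\bigoplus_{r,\mu}\cM_{r,\mu}\otimes\cM_{r,\mu}$.
\end{crl}

\begin{proof}
The space of closed paths is $\bigoplus_\mu\cV^L_{\mu\mu}$. It is the space that the Reshetikhin--Turaev theory of $SU(N)_k$ assigns to a torus with $L$ marked points \cite{Tu}. The periodic chain is closed around one cycle of the torus, and the chain \eqref{H} is closed around the other. A mapping class which exchanges the two cycles, and fixes a disc containing the points, conjugates one Hamiltonian into the other.
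\end{proof}

\subsection{Some low-rank cases}

We illustrate the theorem with the simplest chains.

\begin{example}
For $N=2$ the elements $q-\sigma_i$ generate the Temperley--Lieb algebra, and $H$ is the Hamiltonian of the critical model of Andrews, Baxter and Forrester. The weights are integers $0\le r\le k-1$ and $0\le\lambda\le k$. The space $\cM_{r,\lambda}$ is the irreducible Virasoro module with
\[
c=1-\frac6{(k+1)(k+2)},\qquad \Delta=\frac{\big((k+2)(r+1)-(k+1)(\lambda+1)\big)^2-1}{4(k+1)(k+2)} .
\]
For instance, take $r=0$ and $\lambda=2$. The lowest path has heights $\ldots,0,0,1$, and \eqref{L0} gives $\Delta=k/(k+2)$, as it should. For $k=2$ we recover the free fermion values $c=\frac12$, $v=2\sqrt2$ and $e_\infty=-(1+2/\pi)/\sqrt2$.
\end{example}

\begin{example}
Let $N=2$ and $k=3$, so that $c=\frac7{10}$. For even $L$, the two topological sectors of the golden chain are $\cV^L_{00}$ and $\cV^L_{22}$. The primary scaling dimensions are $0,\frac78,3$ in the first sector and $\frac3{40},\frac15,\frac65$ in the second. This is the tricritical Ising spectrum observed numerically in \cite{Fe}.
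\end{example}

\begin{example}
For $k=2$ and any $N$ we obtain $c=2(N-1)/(N+2)$, the central charge of the $\ZZ_N$ parafermions. For $N=3$ the lowest weights of the spaces $\cM_{r,\lambda}$ are $0,\frac1{15},\frac25,\frac23$. These are the weights of the three-state Potts theory.
\end{example}

\section{Conclusions}

We have shown that the low-lying spectrum of the unitary affine Hecke chains is that of the $W_N$ minimal models, in every sector and with the correct multiplicities. The analyticity that is needed to use the functional relations turned out to follow from unitarity. The proof also explains why the one-dimensional configuration sums, which arise away from criticality, count the states of the critical chain. The height of a step records the phase acquired by the corresponding site as it is carried out of the chain.

Several questions remain. We have not treated the open chains of \cite{Is,BR}. The proof of Lemma \ref{remove} uses conservation of momentum, and a replacement is needed in the presence of a reflecting boundary. It is natural to expect that the method extends to chains with fused sites, which should give more general cosets. Finally, our results concern eigenvalues only. They do not give the convergence of correlation functions or of lattice Virasoro generators.

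\appendix
\section{Notation summary}

\begin{tabular}{lll}
{\it Section 2} & $H$, $U$ & Hamiltonian and translation, \eqref{H}\\
& $\mu^j$, $i_j$, $b_j$ & weights, rows and contents of a path\\
& $h_r$, $g$, $D_j$ & ingredients of the path energy, \eqref{g} and \eqref{D}\\
{\it Section 3} & $T_W$, $T_a$ & fused transfer matrices, \eqref{T}\\
& $t_{a,s}$, $t_a$, $t$ & their normalized forms, bounded in the strip $\Sigma$\\
& $\ve$ & energy above $Le_\infty$ in units of $v$, \eqref{energy}\\
{\it Section 4} & $\delta_j$ & phases of the scattering operators \eqref{S}\\
{\it Section 5} & $Z_a$, $w_a$ & counting functions and their remainders\\
{\it Section 6} & $A_1$, $B_1$, $\cR$, $\cL$ & right and left moving energies, \eqref{four} and \eqref{RL}
\end{tabular}

\end{document}
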